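\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
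\DeclareMathOperator{\ord}{ord}

\title[Semi-ampleness of pluricanonical Hodge line bundles]{Semi-ampleness of pluricanonical Hodge line bundles associated to families of minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\det f_*\sO_X(m(K_{X/Y}+\Delta))$ is semi-ample for sufficiently divisible $m$, where $f$ is a locally stable family of good minimal models of any Kodaira dimension, with normal generic fiber, over a normal projective base. It follows that normalized moduli spaces of klt good minimal models have canonical projective compactifications of Baily--Borel type. For $m=1$ semi-ampleness fails.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove the semi-ampleness of the line bundles
\[
\lambda_m:=\det f_*\sO_X(m(K_{X/Y}+\Delta)).
\]
Here $f:(X,\Delta)\to Y$ is a \emph{family of good minimal models}: a projective, locally stable family with connected fibers such that $K_{X/Y}+\Delta$ is $f$-semi-ample. The numerical positivity of Hodge bundles is known to survive severe degenerations. For example, Patakfalvi \cite{Pat} proved that the dual of $R^1f_*\sO_X$ is nef for Du Bois families, and the nefness of $\lambda_m$ follows from work of Fujino \cite{Fuj16,Fuj18}. To construct moduli spaces, however, one needs sections.

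Semi-ampleness was known at the two ends of the range of the Kodaira dimension $\kappa$ of the fibers. For fibers of general type it comes from the projectivity of the moduli space of stable pairs \cite{Fuj18,KP17,PX17}. For $\kappa=0$ it is the b-semi-ampleness conjecture, proved by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}. In between, Kawamata \cite{Kaw85} bounded the Iitaka dimension of $\lambda_m$ from below, and Viehweg \cite{Vie95,Vie10} constructed quasi-projective moduli spaces and nef extensions of direct images. For klt good minimal models, Jiang \cite{Jia26} proved that the normalized moduli space is quasi-projective. For $\kappa=1$, Hattori \cite{Hat26} mapped the seminormalized moduli space to a projective space of quasimaps, and proved that the CM line bundle is ample on the normalization, under an assumption on the Iitaka fibers. We treat all $\kappa$ at once.

For sufficiently divisible $m$, the class of $\lambda_m$ in $\Pic(Y)_\bQ$ is a polynomial in $m$ of the form $\frac{m^{\kappa+1}}{(\kappa+1)!}\lambda_\infty+O(m^\kappa)$. For a stable family, $\lambda_\infty$ is the CM line bundle.

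\begin{theorem}\label{thm:main}
Let $f:(X,\Delta)\to Y$ be a family of good minimal models over a normal projective variety. Then $\lambda_\infty$ is semi-ample. If the generic fiber is normal, then for every sufficiently divisible $m$ the line bundle $\lambda_m$ is semi-ample, and it defines the same contraction $Y\to Y^{\can}$ as $\lambda_\infty$.
\end{theorem}

\begin{corollary}\label{cor:fibration}
Let $f:(X,\Delta)\to Y$ be a projective, locally stable family with connected fibers over a smooth projective variety. If the geometric generic fiber is klt and has a good minimal model, then $\lambda_m$ is semi-ample for every sufficiently divisible $m$.
\end{corollary}

In particular, this applies to the weakly semi-stable models \cite{AK00} of any algebraic fiber space whose geometric generic fiber has a good minimal model. (A proof of abundance has been announced in \cite{Ope26}. We do not use it.)

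\begin{remark}
Theorem \ref{thm:main} cannot be proved by finding enough sections on the total space. Keel \cite{Kee99} showed that $K_{X/Y}$ need not be semi-ample even for stable curves; see also \cite{FS25}. Hence the vector bundles $f_*\sO_X(m(K_{X/Y}+\Delta))$ need not be semi-ample either.
\end{remark}

The main application is to moduli spaces. We need only the following properties of them.

\begin{definition}\label{def:moduli}
A \emph{moduli space of klt good minimal models} is a separated algebraic space $M$ of finite type, together with a proper surjection $q:V\to M$ from a reduced scheme and a family of good minimal models over $V$ with klt fibers, such that
\begin{enumerate}
\item[(M1)] geometric points of $V$ with the same image in $M$ have isomorphic fibers, and
\item[(M2)] any given pair occurs over at most countably many closed points of $M$.
\end{enumerate}
A family over a normal variety $Y$ is \emph{classified} by $\mu:Y\dashrightarrow M$ if its fiber over the geometric generic point $\bar\eta$ is crepant birational to the pair attached to $\mu(\bar\eta)$.

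A \emph{descent} of $\lambda_m$ is a line bundle $\sN$ on $M$ with an isomorphism $q^*\sN\cong\lambda_m^{\otimes p}$, $p>0$, subject to one condition. At two geometric points of $V$ with the same image, the resulting identification of the fibers of $\lambda_m^{\otimes p}$ must be induced by an isomorphism of the pairs.
\end{definition}

Viehweg's space $P_h$ of manifolds with semi-ample canonical bundle, polarized up to numerical equivalence, is an example, by \cite[Theorems 1.14 and 9.25]{Vie95} and the properness of $\Pic^\tau$. So is the coarse space of any separated Deligne--Mumford stack of finite type of polarized klt good minimal models that satisfies (M2). In the latter case descents exist, because a power of every line bundle descends to the coarse space. Any space that is finite over an example, such as its normalization, is again an example.

\begin{theorem}\label{thm:BB}
Let $M$ be a moduli space of klt good minimal models, and let $m$ be sufficiently divisible or $\infty$.
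\begin{enumerate}
\item If $M$ is normal and irreducible, then it is a dense open subset of a unique normal projective variety $M^*$ carrying ample $\bQ$-line bundles $\Lambda_m$ with the following property. Whenever a family of good minimal models over a normal projective variety $Y$ is classified by $\mu:Y\dashrightarrow M$, the map $\mu$ extends to a morphism $Y\to M^*$, and $\mu^*\Lambda_m=\lambda_m$ for $m=\infty$ and for all $m$ that are sufficiently divisible for that family.
\item For arbitrary $M$, possibly non-normal or non-reduced, every descent of $\lambda_m$ is ample.
\end{enumerate}
\end{theorem}

For canonically polarized manifolds $M^*$ is the normalized compactification by stable varieties, and for Calabi--Yau manifolds it is the Baily--Borel compactification of \cite{BFMT}. Part (2) is not a formal consequence of (1), since on a non-proper space ampleness does not descend from the normalization. This obstacle is pointed out in \cite{Hat26}.

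Theorem \ref{thm:main} has no analog for the classical Hodge bundles, even for stable families, whose fibers are Du Bois. Catanese and Dettweiler \cite{CD17} showed that $f_*\omega_{X/Y}$ need not be a semi-ample vector bundle, and \cite{BFMT} contains variations of Hodge structure whose Hodge line bundle is not semi-ample. We give an example for the determinant in a stable family.

\begin{theorem}\label{thm:example}
There is a stable family $f:X\to Y$ of threefolds over a smooth projective threefold, with smooth general fiber, such that $\det f_*\omega_{X/Y}\cong(\det R^3f_*\sO_X)^{-1}$ is nef but not semi-ample.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:BB} rest on the next two statements, which are proved in Section \ref{sec:ingredients}. We write $h:Z\to Y$ for the relative canonical model of $f$, and $A$ for the $h$-ample $\bQ$-line bundle that pulls back to $K_{X/Y}+\Delta$.

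\begin{proposition}\label{prop:chart}
Let $f$ be a family of good minimal models with normal generic fiber over a smooth projective variety $Y$, and let $y\in Y$ be a closed point. There is an effective $\bQ$-divisor $\Gamma$ on $Z$ such that $K_{Z/Y}+\Gamma\sim_\bQ A$ and $(Z,\Gamma)\to Y$ is stable over a neighborhood of $y$.
\end{proposition}

\begin{proposition}\label{prop:zero}
Let $f$ be a family of good minimal models with klt generic fiber over a smooth projective curve $C$. Then $\deg\lambda_\infty=0$ if and only if, after a finite cover of $C$, the generic fiber is crepant birational to a constant klt good minimal model.
\end{proposition}

Proposition \ref{prop:chart} is where b-semi-ampleness enters. It gives a map from a neighborhood of $y$ to a moduli space of stable pairs. These maps involve choices and do not glue. Nevertheless, the sections pulled back through them extend to all of $Y$, because $\Gamma$ is effective everywhere and the stable limit has the smallest lattice of pluricanonical forms. The last fact is a form of the minimizing property of Wang and Xu \cite{WX14}; see also \cite{IZ26}. For $\kappa=1$, \cite{PX17} and \cite{WX14} were already combined in \cite{Hat26}, following \cite{HH25}, by way of a moduli space of quasimaps from curves. Our argument needs no such space. Proposition \ref{prop:zero} is due to Kawamata \cite{Kaw85} for canonical singularities and $\Delta=0$, and to Ambro \cite{Amb05} for $\kappa=0$.

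\subsection{Notation}

We work over $\bC$. Boundaries are effective $\bQ$-divisors, and $a(Q;X,\Delta)$ is the discrepancy of $Q$. Families have reduced bases, and \emph{locally stable} and \emph{stable} are meant as in \cite[Chapter 4]{Kol23}. For a family $f$ we set $L:=K_{X/Y}+\Delta$ and $\sE_m:=f_*\sO_X(mL)$. A birational map of pairs is \emph{crepant} if the two log canonical divisors have the same pullback to a common resolution. Equalities of line bundles are taken in $\Pic_\bQ$. ``For divisible $m\le\infty$'' means for $m=\infty$ and for all positive multiples of a suitable integer.

We use the following results throughout.
\begin{enumerate}
\item[(R1)] \cite[4.45, 4.54--4.57]{Kol23}. Let $Y$ be smooth. Then $f:(X,\Delta)\to Y$ is locally stable if and only if $(X,\Delta+f^*H)$ is slc for every snc divisor $H$, locally on $Y$. If $f$ is flat and proper and this holds for one $H$ with $\dim Y$ components through $y$, then $f$ is locally stable over a neighborhood of $y$. The lc centers of a locally stable family dominate $Y$. If its generic fiber is normal, its relative minimal models are locally stable.
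\item[(R2)] \cite{Kol23,KP17,PX17}. Given a stable family over a dense open subset $U$ of a projective variety $Y$, there is a generically finite surjection $\pi:T\to Y$ from a smooth projective variety such that the family over $\pi^{-1}(U)$ extends to a stable family over $T$. For a stable family over a smooth projective base and divisible $m\le\infty$, the class $\lambda_m$ is the pullback of an ample class on the moduli space of stable pairs. So it is semi-ample, and it has degree zero exactly on the curves over a finite cover of which the family is a product.
\item[(R3)] \cite[Theorems 1.1 and 2.12]{HX13}. A klt pair projective over $Y$ has a good minimal model over $Y$ if its geometric generic fiber has a good minimal model.
\end{enumerate}

\section{The proof of semi-ampleness}\label{sec:main}

We prove Theorem \ref{thm:main} and Corollary \ref{cor:fibration} at the end of this section, assuming Proposition \ref{prop:chart}. The main step is the comparison with a stable family in Proposition \ref{prop:compare}. We begin with three lemmas.

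\begin{lemma}\label{lem:free}
For a family of good minimal models and $m>0$ such that $mL$ is Cartier, $\sE_m$ is locally free and commutes with base change.
\end{lemma}

\begin{proof}
By Grauert's theorem it suffices to show that $h^0(X_y,mL_y)$ is locally constant, so we may assume that $Y$ is a smooth curve. Then $(X,\Delta)$ is slc, its strata dominate $Y$, and $mL-(K_X+\Delta)$ is $f$-semi-ample. Under these hypotheses all $R^if_*\sO_X(mL)$ are torsion-free by \cite[Theorem 1.12]{Fuj14}. Hence they are locally free, and we conclude by cohomology and base change.
\end{proof}

Consequently $h:Z\to Y$ is flat, has reduced fibers and commutes with base change. We denote the dimension of its fibers by $\kappa$. The map $g:X\to Z$ satisfies $g_*\sO_X=\sO_Z$, so $\sE_m=h_*\sO_Z(mA)$ for sufficiently divisible $m$. If $Y$ and the generic fiber are normal, then so are $X$ and $Z$.

For any flat projective $h$ with fibers of dimension $\kappa$, any $h$-ample $A$ and sufficiently divisible $r$, there are line bundles $\sM_i$ and functorial isomorphisms \cite[Theorem 4]{KM76}
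\begin{equation}\label{eq:KM}
\det h_*\sO_Z(krA)\cong\bigotimes_{i=0}^{\kappa+1}\sM_i^{\otimes\binom ki}\qquad(k\ge1).
\end{equation}
By definition $\lambda_\infty=r^{-\kappa-1}\sM_{\kappa+1}$. Since $\sM_{\kappa+1}$ is a finite difference of the $\lambda_{kr}$, isomorphisms of the sheaves $\sE_m$ induce isomorphisms of this multiple of $\lambda_\infty$.

\begin{lemma}\label{lem:norm}
Let $\pi:T\to Y$ be a surjection of normal projective varieties and $\lambda\in\Pic(Y)_\bQ$. If the stable base locus of $\pi^*\lambda$ misses $\pi^{-1}(y)$, then that of $\lambda$ misses $y$. Moreover, $\pi^*$ is injective on $\Pic(Y)_\bQ$.
\end{lemma}

\begin{proof}
By Stein factorization we may assume that $\pi$ is finite. Take the norm of a section that vanishes at no point over $y$. The norm also gives the injectivity.
\end{proof}

\begin{lemma}\label{lem:forms}
Let $S$ be the spectrum of the local ring of a smooth variety at a prime divisor. Let $(X,\Delta)$ and $(X',\Delta')$ be normal pairs, flat and proper over $S$, with crepant birational generic fibers. If the first is locally stable and the second has reduced special fiber, then
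\[
H^0(X,m(K_{X/S}+\Delta))\subseteq H^0(X',m(K_{X'/S}+\Delta'))
\]
for sufficiently divisible $m$.
\end{lemma}

\begin{proof}
An element $s$ of the left side is a rational $m$-canonical form with $\ord_Qs\ge m\,a(Q;X,\Delta)$ for every divisor $Q$ over $X$. Let $Q$ be a prime divisor on $X'$. If $Q$ is horizontal, then $-a(Q;X,\Delta)$ is its coefficient in $\Delta'$. If $Q$ is vertical, then a uniformizer $t$ of $S$ has $\ord_Qt=1$. As $(X,\Delta+X_0)$ is lc, we get $a(Q;X,\Delta)\ge-1+\ord_Qt=0$. Since $\Delta'\ge0$, in both cases $s$ has at most the allowed pole along $Q$.
\end{proof}

\begin{proposition}\label{prop:compare}
Let $h:Z\to T$ be a flat projective morphism with reduced fibers from a normal variety to a smooth one. Let $\Gamma\ge0$ be such that $A:=K_{Z/T}+\Gamma$ is $\bQ$-Cartier and $h$-ample, and define $\lambda_m$ using $h_*\sO_Z(mA)$. Suppose that $(Z,\Gamma)$ agrees over a dense open set $T_0$ with a stable family $(Z^s,\Gamma^s)\to T$, whose line bundles we denote by $\lambda_m^s$. Then for divisible $m\le\infty$,
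\[
\lambda_m=\lambda_m^s+E_m,
\]
where $E_m$ is effective, and $\Supp E_m$ is disjoint from $T_0$ and independent of $m$.
\end{proposition}

\begin{proof}
Put $A^s:=K_{Z^s/T}+\Gamma^s$, and let $R_m$ and $R^s_m$ be the direct images of $\sO_Z(mA)$ and $\sO_{Z^s}(mA^s)$. Choose $r$ so that these are locally free for all positive multiples $m$ of $r$, so that \eqref{eq:KM} holds for both families, and so that $\bigoplus_kR_{kr}$ is generated in degree one. The identification over $T_0$ gives a rational section of $\lambda_m-\lambda_m^s$, also for $m=\infty$. Let $E_m$ be its divisor.

Localize at a prime divisor $P\subseteq T\setminus T_0$, with local ring $\sO$ and uniformizer $t$. By Lemma \ref{lem:forms}, $R_m^s\subseteq R_m$. Hence the coefficient of $P$ in $E_m$ is
\[
e(m)=\operatorname{length}(R_m/R_m^s)\ge0 .
\]
By the functoriality of \eqref{eq:KM}, its coefficient in $E_\infty$ is $e(\infty)=(\kappa+1)!\lim e(m)/m^{\kappa+1}$. It remains to show that $e(m)=0$ if and only if $e(\infty)=0$.

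If $e(m)=0$, then $e(km)=0$ for all $k$, because $R_m$ generates $R_{km}$. So $e(\infty)=0$.

If $e(m)>0$, pick $s\in R_m\setminus R_m^s$. As a section of $mA^s$, it has a pole along some component $Q$ of the special fiber of $Z^s$. Since $A^s$ is ample, for $k\gg0$ there are $u_1,\dots,u_N\in R^s_{km}$ whose restrictions to $Q$ are linearly independent over $\sO/t$, where $N\ge ck^\kappa$ for a constant $c>0$. The special fiber is reduced, so $\ord_Q\sum a_iu_i=\min_i\ord_Pa_i$ for all $a_i\in\sO$. Therefore the kernel of
\[
\sO^N\to R_{2km}/R^s_{2km},\qquad(a_i)\mapsto s^k\sum a_iu_i
\]
lies in $t^k\sO^N$. It follows that $e(2km)\ge kN\ge ck^{\kappa+1}$, and so $e(\infty)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:free} and \ref{lem:norm} we may assume that $Y$ is smooth.

Suppose first that the generic fiber is normal. Fix a closed point $y\in Y$. By Proposition \ref{prop:chart} there is a boundary $\Gamma$ with $K_{Z/Y}+\Gamma\sim_\bQ A$ such that $(Z,\Gamma)$ is stable over an open set $U\ni y$. Let $\pi:T\to Y$ and $(Z^s,\Gamma^s)\to T$ be given by (R2). (If $\kappa=0$, this is the trivial family of points.)

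The base change $Z_T$ is the relative canonical model of $X_T$, so it is normal and has reduced fibers. Hence $Z_T\to T$ is smooth outside a subset of codimension at least two. On the smooth locus we can pull back $\Gamma$. Taking the closure gives $\Gamma_T\ge0$ such that $K_{Z_T/T}+\Gamma_T$ is the pullback of $K_{Z/Y}+\Gamma$. Now Proposition \ref{prop:compare} yields, for divisible $m\le\infty$,
\begin{equation}\label{eq:decomposition}
\pi^*\lambda_m=\underbrace{\lambda_m^s}_{\text{semi-ample by (R2)}}+\underbrace{E_m}_{\text{effective, disjoint from }\pi^{-1}(U)} .
\end{equation}
By Lemma \ref{lem:norm}, the stable base locus of $\lambda_m$ misses $U$. Finitely many such sets $U$ cover $Y$, so $\lambda_m$ is semi-ample for divisible $m\le\infty$.

Let $C\subseteq Y$ be a curve. It meets one of these sets $U$. Choose a curve $C'$ in the corresponding $T$ that maps onto $C$. Then $C'\not\subseteq\Supp E_m$, so both terms of \eqref{eq:decomposition} are non-negative on $C'$, and
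\begin{equation}\label{eq:null}
\lambda_m\cdot C=0\iff\lambda_m^s\cdot C'=0\ \text{ and }\ C'\cap\Supp E_m=\emptyset .
\end{equation}
The right side does not depend on $m$. Hence all the $\lambda_m$ define the same contraction.

Finally, let the generic fiber be arbitrary. After an alteration of $Y$, its components are geometrically irreducible. By (R1), the components $(X_i,\Delta_i)$ of the normalization of $(X,\Delta)$, with the conductor included in the boundary, are families of good minimal models. Their relative canonical models are finite over $Z$, compatibly with the polarizations, and they cover $Z$. By Grothendieck--Riemann--Roch, $c_1(\lambda_\infty)=h_*(A^{\kappa+1}\cap[Z]_{\dim Y+\kappa})$ in the rational Chow group. The projection formula then writes $\lambda_\infty$ as a non-negative rational combination of the classes $\lambda_\infty(X_i,\Delta_i)$, which are semi-ample.
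\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibration}]
By (R1) the pair $(X,\Delta)$ is klt, so by (R3) it has a good minimal model over $Y$. This model is locally stable by (R1), and it has the same sheaves $\sE_m$ for sufficiently divisible $m$. Apply Theorem \ref{thm:main} to it.
\end{proof}

\section{The construction of the compactification}\label{sec:BB}

We prove Theorem \ref{thm:BB} assuming Proposition \ref{prop:zero}, after three lemmas on crepant birational families.

\begin{lemma}\label{lem:invariance}
Let $f$ and $f'$ be families of good minimal models with klt generic fibers over a normal variety $S$, and let $\beta$ be a crepant birational map between the generic fibers.
\begin{enumerate}
\item For sufficiently divisible $m$, the map $\beta$ induces an isomorphism $\sE_m\cong\sE'_m$.
\item Let $s\in S$ be a point, not necessarily closed, at which $f$ has klt fiber. After an extension of $k(s)$, the two fibers over $s$ are crepant birational, by a map that induces the isomorphism of (1) at $s$. If $s$ has codimension one, this map is the restriction of $\beta$.
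\end{enumerate}
\end{lemma}

\begin{proof}
Both sheaves are locally free, so (1) can be checked in codimension one. There it follows from Lemma \ref{lem:forms}, applied in both directions.

For (2), pull back to a divisorial valuation ring centered at $s$. The bundles $mL$ and $mL'$ are generated by the same module of rational forms. So $\beta$ is a crepant map from $(X,\Delta)$ to $(X',\Delta')$, and hence from $(X,\Delta+X_0)$ to $(X',\Delta'+X_0')$. By inversion of adjunction, $X_0$ is the only divisor of discrepancy $-1$ for $(X,\Delta+X_0)$. Therefore $X_0'$ is irreducible and is the birational transform of $X_0$, and $(X',\Delta'+X_0')$ is plt. In particular $X_0'$ is normal. Adjunction on a common resolution shows that $X_0\dashrightarrow X_0'$ is crepant and compatible with the restriction of forms.
\end{proof}

By spreading out and specializing, the two fibers in (2) are already crepant birational over the algebraic closure of $k(s)$.

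\begin{lemma}\label{lem:extend}
Let $(F,\Delta_F)$ be a geometrically connected klt good minimal model over a finitely generated extension $\Bbbk$ of $\bC$. There is a family of good minimal models over a smooth projective variety $T$, with $\bC(T)$ finite over $\Bbbk$, whose generic fiber is crepant birational to $(F,\Delta_F)_{\bC(T)}$.
\end{lemma}

\begin{proof}
For a general very ample divisor $D$, the pair $(F,\Delta_F+\frac12D)$ is klt and stable. By (R2) it extends to a stable family over some such $T$, and the total space is a klt pair by (R1). Take a small $\bQ$-factorialization \cite{BCHM} and remove the closure of $\frac12D$ from the boundary. The result is locally stable by (R1). Its good minimal model over $T$, which exists by (R3), is the required family.
\end{proof}

\begin{lemma}\label{lem:countable}
Up to isomorphism, only countably many projective pairs are crepant birational to a given projective klt pair.
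\end{lemma}

\begin{proof}
Let $\tilde F$ be a $\bQ$-factorial terminalization of the given pair \cite{BCHM}. Any crepant birational pair $F_i$ is a birational contraction of $\tilde F$, since its prime divisors have non-positive discrepancy. Its boundary is the pushforward of that of $\tilde F$. Let $D_i$ be the pullback to $\tilde F$ of an ample divisor $H_i$ on $F_i$. It is enough to see that $D_1\equiv D_2$ implies $F_1\cong F_2$, compatibly with the maps from $\tilde F$. On a common resolution, with maps $p$ to $\tilde F$ and $p_i$ to $F_i$, we have $p^*D_i=p_i^*H_i+N_i$, where $N_i$ is effective and $p_i$-exceptional. The negativity lemma gives $N_1=N_2$. So $p_1$ and $p_2$ contract the same curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BB}(1)]
We may replace $V$ by a closed subvariety that is generically finite and surjective over $M$. Apply Lemma \ref{lem:extend} to its generic fiber, pass to a Galois closure over $\bC(M)$, with group $G$, and resolve equivariantly. We obtain a smooth projective $G$-variety $T$ with a morphism to a compactification of $V$, and a family of good minimal models $f_T$ over $T$, whose generic fiber is crepant birational to the one pulled back from $V$. The preimage $T^\circ$ of $V$ is proper over $M$. Hence it is the whole domain of definition of $T\dashrightarrow M$, and it is $G$-invariant.

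Lemma \ref{lem:invariance}(2), applied over $T^\circ$, gives the first of the following two facts.
\begin{enumerate}
\item[(a)] Every geometric fiber of $f_T$ over $T^\circ$ is crepant birational to the pair attached to the image point in $M$.
\item[(b)] A curve $C\subseteq T$ meeting $T^\circ$ has $\lambda_\infty\cdot C=0$ if and only if $C\cap T^\circ$ maps to a point of $M$.
\end{enumerate}
The ``if'' part of (b) follows from (a) and Proposition \ref{prop:zero}. Conversely, let $\lambda_\infty\cdot C=0$. By the same two statements, the pairs attached to the images of general points of $C$ are crepant birational to each other. By Lemma \ref{lem:countable} and (M2) the image of $C\cap T^\circ$ is countable, so it is a point.

For $\gamma\in G$, the families $f_T$ and $\gamma^*f_T$ have crepant birational generic fibers after a finite cover. So $\gamma^*\lambda_m=\lambda_m$, by Lemmas \ref{lem:invariance}(1) and \ref{lem:norm}. Therefore $G$ acts on the variety $T^{\can}$ of Theorem \ref{thm:main}. Define
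\[
\psi:T\to M^*:=T^{\can}/G .
\]
The invariant ample classes on $T^{\can}$ descend to ample classes $\Lambda_m$ with $\psi^*\Lambda_m=\lambda_m$.

The map $T^\circ/G\to M$ is proper and birational, and $M$ is normal. By (b) its fibers are contracted in $M^*$, so $\psi$ induces a morphism $j:M\to M^*$. Again by (b), $T\to T^{\can}$ is birational and $j$ contracts no curve. So $j$ is birational and quasi-finite, and it is an open immersion by Zariski's main theorem.

Now let a family $f$ over $Y$ be classified by $\mu$. Choose a normal projective variety $Y'$, a generically finite surjection $b:Y'\to Y$ and a morphism $a:Y'\to T$ whose image meets $T^\circ$, such that $\psi a=\mu b$ generically. By (a), after enlarging $Y'$, the generic fibers of $a^*f_T$ and $b^*f$ are crepant birational. Lemma \ref{lem:invariance}(1) then gives
\[
b^*\lambda_m=(\psi a)^*\Lambda_m .
\]
Hence $\psi a$ contracts every curve contracted by $b$. This means that the closure of the graph of $\mu$ in $Y\times M^*$ is finite over $Y$. As $Y$ is normal, $\mu$ extends to a morphism, and $\mu^*\Lambda_m=\lambda_m$ by Lemma \ref{lem:norm}.

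For uniqueness, note that $T$ maps onto any two such compactifications, contracting the same curves. So its image in their product is finite and birational over both.
\end{proof}

The induction in the next proof is modeled on \cite[Theorem 5.4]{BBT23}.

\begin{proof}[Proof of Theorem \ref{thm:BB}(2)]
Let $\sN$ be a descent of $\lambda_m$. We replace it by powers freely, and we write $\lambda$ for the corresponding power of $\lambda_m$.

\emph{Step 1: the extension of $\sN$ to $M^*$.} Consider a family over a normal projective variety $Y$, classified by $\mu$. On some normal projective $Y'$ surjecting onto $Y$, choose a rational lift of $\mu$ to $V$ and a crepant birational map between the two resulting generic fibers. These give a rational isomorphism $\mu^*\sN\dashrightarrow\lambda$ on $Y'$, which we call \emph{natural}. By the definition of a descent, two natural isomorphisms differ, on a common $Y'$, by the action of a crepant birational self-map of the generic fiber. By Lemma \ref{lem:invariance}(1) this action is an automorphism of a line bundle on $Y'$, that is, a constant.

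Assume that $M$ is normal and irreducible. We claim that $\sN$ extends to an ample line bundle $\sN^*$ on $M^*$ such that all natural isomorphisms extend to isomorphisms $\mu^*\sN^*\cong\lambda$.

Keep the notation of the previous proof, and choose $\sN^*$ with $\psi^*\sN^*\cong\lambda$. By Lemma \ref{lem:invariance}(1), the natural isomorphism on $T$ is a true isomorphism over $T^\circ$. So we obtain $\theta:\psi^*\sN\cong\psi^*\sN^*$ over $T^\circ$. Natural isomorphisms are unique up to constants, so the $G$-conjugates of $\theta$ have the same divisor on $T$, and they are constant multiples of $\theta$. Hence a power of $\theta$ is invariant, and it descends to an isomorphism over $M$. This proves the claim for $Y=T$. For general $Y$, pull back by $a:Y'\to T$. By Lemma \ref{lem:invariance}(2), the pullback of the natural isomorphism on $T$ is natural, after enlarging $Y'$. This proves the claim.

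\emph{Step 2: sections vanishing at infinity.} Let $M$ be arbitrary and $W\subseteq M$ a closed subspace. Let $W^\nu$ be the normalization of $W_{\red}$. Let $W^*$ be the disjoint union of the compactifications of its components, and set $\partial:=W^*\setminus W^\nu$. Say that a section $s$ of a positive power of $\sN|_W$ \emph{vanishes at infinity} if its pullback extends over $W^*$ to a section of that power of $\sN^*$ vanishing on $\partial$. Then $W^\nu_s=W^*_s$ is affine, so $W_s$ is affine by Chevalley's theorem.

We show by induction on $\dim W$ that these sections have no common zero. For $W=M$ this proves that $M$ is a scheme and $\sN$ is ample. The induction involves finitely many $W$, which do not depend on $m$, so one divisibility condition on $m$ suffices.

We may assume that $W$ is reduced. Indeed, if $\delta(s)$ is the obstruction to lifting $s$ across a square-zero thickening, then $\delta(s^N)=Ns^{N-1}\delta(s)$. This is zero for $N\gg0$, since $W_s$ is affine.

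Let $W_1\subseteq W$ and $W_1'\subseteq W^\nu$ be the conductor subspaces, and let $S\subseteq W^*$ be the scheme-theoretic closure of $W_1'$. A section on $W^\nu$ descends to $W$ if and only if its restriction to $W_1'$ comes from $W_1$. If $x\in W\setminus W_1$, we can therefore use a section on $W^*$ that vanishes on $S\cup\partial$ but not at $x$.

If $x\in W_1$, the induction gives a section $s$ on $W_1$ that vanishes at infinity, with $s(x)\ne0$. Let $C\to S$ be a smooth projective curve meeting $W_1'$. After a finite cover, $C$ also maps to $W_1^*$, and by Lemma \ref{lem:extend} it carries a family classified by these maps. By Step 1, the two pullbacks of $\sN^*$ are the same extension of $\sN$ to $C$. The preimages of the two boundaries agree as well: both are the set where $C\dashrightarrow M$ is undefined. So $s$ is regular on $C$ and vanishes over $\partial$. As $C$ is arbitrary, the same holds on the normalization of $S_{\red}$.

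On an affine open set $\Spec B\subseteq S$ trivializing $\sN^*$, let $J$ be the ideal of $\partial$. By what we have shown, $B[s]$ is finite over $B$, and $s$ lies in the radical of $JB[s]$. Also $J^cB[s]\subseteq B$ for some $c$, because $B[s]/B$ is supported on $\partial$. Hence $s^N\in J^{c+1}B[s]\subseteq J$ for $N\gg0$. So $s^N$ extends to $S$, and then by zero to $S\cup\partial$. By Serre vanishing a further power lifts to $W^*$. The lift descends to $W$, vanishes at infinity and is non-zero at $x$.
\end{proof}

\section{Stable boundaries and families of degree zero}\label{sec:ingredients}

It remains to prove Propositions \ref{prop:chart} and \ref{prop:zero}. Both use the canonical bundle formula \cite{Amb05,FG14}, which we recall.

Let $(X,\Delta)$ be a projective lc pair and $g:X\to Z$ a contraction with $K_X+\Delta\sim_\bQ g^*D$. On each projective birational model $\sigma:Z'\to Z$, write
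\[
\sigma^*D=K_{Z'}+B'+J'.
\]
The coefficient of a prime divisor $P$ in the discriminant $B'$ is one minus the log canonical threshold of the pullback of $P$, computed over the generic point of $P$ on a crepant model of $(X,\Delta)$. So it is at most $1$, and $\sigma_*B'\ge0$. Adding $g^*D_1$ to $\Delta$ adds $\sigma^*D_1$ to $B'$. Above a sufficiently high model, $K_{Z'}+B'$ and the moduli part $J'$ are compatible with pullback. On such models $J'$ is semi-ample, by \cite[Theorem 1.5]{BFMT}.

\begin{proof}[Proof of Proposition \ref{prop:chart}]
Choose an snc divisor $H$ on $Y$ with $\dim Y$ components through $y$. Apply the canonical bundle formula to $g:X\to Z$, with $D=h^*K_Y+A$. Take $Z'$ smooth and so high that $J'$ is semi-ample and $\Supp B'\cup\Supp\sigma^*h^*H$ is snc. The pair $(X,\Delta+f^*H)$ is lc by (R1). Hence its discriminant $B'+\sigma^*h^*H$ has coefficients at most $1$.

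Let $N\ge2$ be such that $|NJ'|$ is base-point free, and let $D'$ be $\frac1N$ times a general member. By Bertini's theorem $(Z',B'+D'+\sigma^*h^*H)$ is sub-lc. Set $\Gamma:=\sigma_*(B'+D')\ge0$. Since $K_{Z'}+B'+D'\sim_\bQ\sigma^*D$, we have
\[
K_Z+\Gamma\sim_\bQ h^*K_Y+A\qquad\text{and}\qquad\sigma^*(K_Z+\Gamma)=K_{Z'}+B'+D' .
\]
So $(Z,\Gamma+h^*H)$ is lc. As $h$ is flat, (R1) shows that $(Z,\Gamma)\to Y$ is locally stable over a neighborhood of $y$. It is stable there because $A$ is $h$-ample.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
The ``if'' part follows from Lemma \ref{lem:invariance}(1). Assume that $\deg\lambda_\infty=0$. Apply \eqref{eq:null} with $Y=C$. After a finite cover of $C$, the stable family $(Z^s,\Gamma^s)$ is a product and all $E_m$ vanish, so that $R_m=R^s_m$ in the notation of Proposition \ref{prop:compare}. Hence $Z=Z_0\times C$, and $L\sim_\bQ p^*A_0$ for the projection $p:X\to Z_0$ and some $\bQ$-divisor $A_0$.

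Set $\Bbbk:=\bC(Z_0)$. The generic fiber of $p$ is a klt pair with a contraction $X_\Bbbk\to C_\Bbbk$, and its relative log canonical divisor is $\bQ$-linearly trivial. Since $\bar\Bbbk\cong\bC$ as fields, our earlier results apply over $\bar\Bbbk$. Fix an ample line bundle $H$ on $X$.

\emph{Step 1: the polarized family $X_{\bar\Bbbk}\to C_{\bar\Bbbk}$ is a product after a finite cover.} Its discriminant is effective, its moduli part is nef, and their sum has degree zero. So the discriminant vanishes, which means that the family is locally stable, and the moduli part has degree zero. By \cite[Theorem 3.3]{Amb05}, the latter implies that after a finite cover $C'\to C_{\bar\Bbbk}$ the generic fiber is isomorphic to a constant klt Calabi--Yau pair $(F,\Delta_F)$.

The group $\Aut^0(F,\Delta_F)$ is an abelian variety of dimension $h^1(F,\sO_F)$ \cite{Amb05,Xu20}. The stabilizer of an ample line bundle in $\Aut(F,\Delta_F)$ is a linear algebraic group, so it is finite. Therefore $\Aut^0(F,\Delta_F)$ acts transitively on each ample component of $\Pic(F)$. After enlarging $C'$, we may thus assume that the generic isomorphism takes $H$ to a constant polarization $H_F$. By Lemma \ref{lem:invariance}(2), the map $F\times C'\dashrightarrow X_{C'}$ is an isomorphism in codimension one. The fibers are integral, so it matches the relatively ample bundles up to a pullback from $C'$. Hence it is an isomorphism.

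\emph{Step 2: the cover can be defined over $\bC$.} Fix a point $c\in C(\bC)$ with klt fiber $(X_c,\Delta_c)$. Let $I\to C_\Bbbk$ be the scheme of isomorphisms of polarized pairs from $(X_c)_\Bbbk\times C$ to $X_\Bbbk$. By Step 1, its pullback to $C'$ is $\Aut(F,\Delta_F,H_F)\times C'$. So $I$ is finite and \'etale over $C_\Bbbk$.

We have $\pi_1(C_\Bbbk)=\pi_1(C)\times\Gal(\bar\Bbbk/\Bbbk)$, where the second factor is the section given by $c$. The identity map is a $\Bbbk$-point of $I$ over $c$, so its stabilizer contains the second factor. Hence the component of $I$ through this point is the base change of a finite \'etale cover of $C$. Replace $C$ by this cover. We obtain a birational map
\[
\beta:X\dashrightarrow X_c\times C
\]
over $Z_0\times C$. Over $\Bbbk$ it is an isomorphism of pairs, equal to the identity over $c$.

\emph{Step 3: $\beta$ is crepant.} Choose a rational relative $m$-canonical form $\theta$ on $X$ such that $\operatorname{div}\theta+m\Delta=mp^*A_0$. By adjunction, its restriction $\theta_c$ satisfies the same equation on $X_c$, and hence on $X_c\times C$. The function $\theta/\beta^*\theta_c$ has no zeros or poles on the projective $\Bbbk$-variety $X_\Bbbk$, and it equals $1$ over $c$. So $\theta=\beta^*\theta_c$. Thus on a common resolution both relative log canonical divisors pull back to the pullback of $A_0$.
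\end{proof}

\section{Failure of semi-ampleness for the classical Hodge bundle}

The example is built from \'etale cyclic covers of degree five of genus two curves, whose Prym varieties were studied in \cite{AP16}. We first need a computation.

\begin{lemma}\label{lem:quadratic}
Let $C$ be a smooth curve of genus two and $\eta\in\Pic(C)$ of order five. For $i=1,2$, let $q_i\in H^0(C,2K_C)$ be the product of generators of the lines $H^0(C,K_C+i\eta)$ and $H^0(C,K_C-i\eta)$. Then $q_1$ and $q_2$ are linearly independent.
\end{lemma}

\begin{proof}
Write $K_C+\eta\sim x+z$. Then $K_C-\eta\sim x'+z'$, where the prime denotes the hyperelliptic involution. If $q_1$ and $q_2$ are proportional, the member of $|K_C+2\eta|$ is contained in $x+z+x'+z'$. So $2\eta$ is one of $\pm\eta$, $0$, $\pm(x-z)$. As $\eta$ has order five, we may assume that $2\eta\sim x-z$. Together with $\eta\sim x+z-K_C$, this gives $x+3z\sim2K_C$. Members of $|2K_C|$ are invariant under the involution, so $z=z'$. Then $x+z\sim K_C$ and $\eta=0$, a contradiction.
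\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $G$ be the group of fifth roots of unity, with tautological character $\chi$. Consider a component of the proper stack of admissible $G$-covers \cite{ACV03} whose general point is a connected \'etale cover of a smooth genus two curve. Let $Y$ be a smooth projective threefold generically finite over it, such that the locus $Y^\circ$ of smooth curves has snc complement. Let $\rho:D\to Y$ be the family of covering curves. It is stable, and $G$ acts freely away from the nodes. For $i\not\equiv0\pmod 5$, the $\chi^i$-eigensheaf $\sL_i$ of $\rho_*\omega_{D/Y}$ is a line bundle. It is nef, being a summand of a nef bundle.

Let $G$ act on the Fermat quintic surface $S$ by $(x_0:x_1:\zeta x_2:\zeta x_3)$. There are finitely many fixed points, and $H^0(S,\omega_S)\cong(\chi^2)^{\oplus2}\oplus(\chi^3)^{\oplus2}$. Set $X:=(D\times S)/G$. On each fiber the action has finitely many fixed points, and over $Y^\circ$ it has none. So $f:X\to Y$ is stable, with smooth general fiber, and
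\[
f_*\omega_{X/Y}\cong\big(\rho_*\omega_{D/Y}\otimes H^0(S,\omega_S)\big)^G\cong\sL_2^{\oplus2}\oplus\sL_3^{\oplus2}.
\]
By the K\"unneth formula, $R^3f_*\sO_X$ is the dual bundle. In particular $\lambda_1=\det f_*\omega_{X/Y}$ is nef.

Let $\bV_i$ be the $\chi^i$-part of $R^1\rho_*\bC$ on $Y^\circ$. For $i=1,\dots,4$ these are Galois conjugate local systems of rank two and signature $(1,1)$, with unipotent local monodromy. The line $\sL_i$ defines a period map $\tau_i$ from the universal cover of $Y^\circ$ to a disc. The Deligne extension of $\bV_2$ is an extension of $\sL_3^{-1}$ by $\sL_2$. Its rational Chern classes vanish, because its residues are nilpotent \cite[Appendix B]{EV86}. Hence
\[
c_1(\lambda_1)=4c_1(\sL_2)\qquad\text{and}\qquad c_1(\lambda_1)^2=0 .
\]
The degree of $\sL_2$ on a curve meeting $Y^\circ$ is the integral of the curvature of the Hodge metric. So it is zero exactly when $\tau_2$ is constant along the curve. At a general point of $Y$ the cotangent space is $H^0(C,2K_C)$, and $d\tau_1$, $d\tau_2$ are non-zero multiples of $q_1$, $q_2$. By Lemma \ref{lem:quadratic} they are independent.

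Suppose that $\lambda_1$ is semi-ample. By the above it defines a contraction of $Y$ onto a curve, and $\tau_2$ is locally constant on the fibers. Shrink $Y^\circ$ so that it is a topological fiber bundle over its image, with smooth connected fiber $F$. The monodromy of $\pi_1(F)$ on $\bV_2$ fixes the values of $\tau_2$ on all nearby fibers. These are infinitely many lines, so it acts by scalars. By Galois conjugation it acts by scalars on $\bV_1$ too. Then $\tau_1$ descends to a bounded holomorphic function on the quasi-projective variety $F$, and so it is constant there. Thus $d\tau_1$ and $d\tau_2$ both vanish along the two-dimensional fibers in the threefold $Y$. This contradicts their independence.
\end{proof}

\end{document}
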